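\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Rm}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Characterization of the albedo operators]{Characterization of the Albedo Operators in Stationary Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which operators are albedo operators of a stationary transport equation with bounded coefficients. In three or higher dimensions they are exactly the operators that obey a size estimate and are causal in every spatial direction. In two dimensions one must add the unique solvability of a family of linear Fredholm equations, whose solutions then give the coefficients. No smallness is assumed. We also show that no planar medium is determined by the data once an arc of the boundary is left out.
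\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\Rm^n$, $n\ge2$, be a bounded convex domain with $C^1$ boundary, filled with a medium of attenuation $a$ and scattering kernel $k$. The density $u(x,\theta)$ of a steady flow of particles through the medium satisfies
\begin{equation}\label{transport}
\theta\cdot\nabla u(x,\theta)+a(x,\theta)u(x,\theta)=\int_{S^{n-1}}k(x,\theta',\theta)u(x,\theta')\,d\theta',
\end{equation}
where $d\theta'$ is the surface measure. With $n(x)$ the outer normal, put
\[
\Gamma_\pm=\{(x,\theta)\in\partial\Omega\times S^{n-1}:\ \pm\theta\cdot n(x)>0\},
\qquad d\xi=|\theta\cdot n(x)|\,dS(x)\,d\theta .
\]
We call $(a,k)$ \emph{admissible} if $a$ and $k$ are real, measurable and bounded, and for every $f\in L^1(\Gamma_-,d\xi)$ there is exactly one solution $u\in L^1(\Omega\times S^{n-1})$ with $u|_{\Gamma_-}=f$. The usual subcritical conditions suffice for this, but we do not impose them. The albedo operator of the pair is $\A f=u|_{\Gamma_+}$.

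Much is known about recovering the medium from $\A$; see the review \cite{Bal}. For $n\ge3$ and $a=a(x)$, Choulli and Stefanov \cite{CS} read the coefficients off the singularities of the kernel of $\A$, and Bal and Jollivet \cite{BJ} proved stability. When $a$ depends on the direction, Stefanov and Tamasan \cite{ST} showed that $\A$ determines $(a,k)$ precisely up to the gauge transformations
\[
\tilde a=a-\theta\cdot\nabla\log\phi,\qquad
\tilde k(x,\theta',\theta)=\frac{\phi(x,\theta)}{\phi(x,\theta')}\,k(x,\theta',\theta),
\qquad \phi|_{\Gamma_\pm}=1 .
\]
McDowall, Stefanov and Tamasan \cite{MST} proved that the gauge class depends Lipschitz continuously on $\A$, and treated refractive media in \cite{MST2}. In the plane, the results of \cite{SU,MST,MST2} require $k$ to be small.

All these theorems start from an operator that is known to come from a medium. Here we ask which operators do. The kernel of $\A$ depends on $4n-4$ variables and $k$ on $3n-2$, so for $n\ge3$ the data must obey many nonlinear constraints. There are constraints for $n=2$ as well, since part of the kernel concerns pairs of rays that do not cross in $\Omega$. Without scattering, the corresponding question is that of the range of a ray transform. It has been answered for the X-ray transform \cite{John,PU}, and for its attenuated \cite{Nov,SaT} and non-Abelian \cite{BP} versions. We know of no answer for \eqref{transport}.

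Our answer consists of two conditions. Let $\LL$ be the set of oriented lines that meet $\Omega$. A line $\ell$ has a direction $\theta_\ell$ and cuts from $\overline\Omega$ a chord of length $|\ell|$, from $x_-(\ell)$ to $x_+(\ell)$. We write $\int_\ell$ for the integral over the chord, and $\ell_{x,\theta}$ for the line through $x$ with direction $\theta$. Both $(\Gamma_\pm,d\xi)$ are identified with $\LL$ with its standard measure, so that $\A$ acts on $L^1(\LL)$. Let
\[
X\psi(\ell)=\int_\ell\psi\,ds,\qquad X^*f(x)=\int_{S^{n-1}}f(\ell_{x,\theta})\,d\theta,\qquad N=XX^* .
\]
The operators $N$ and $N^2$ describe single and double scattering in a uniform isotropic medium. The first condition concerns size only.

\begin{definition}
A bounded operator $\A$ on $L^1(\LL)$ is \emph{dominated} if there are a function $A>0$ on $\LL$ and a constant $C$ such that
\[
|\log A(\ell)|\le C|\ell|,\qquad |\A f-Af|\le C(N+N^2)|f|\quad\text{a.e., for all } f\in L^1(\LL).
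\]
\end{definition}

For the second, call the function on $\Gamma_-\cup\Gamma_+$ that equals $f$ on $\Gamma_-$ and $\A f$ on $\Gamma_+$ the \emph{boundary field} of $f$. Given $\nu\in S^{n-1}$, regard $x\cdot\nu$ as height. The lower ends of the chords form the set
\[
\Gamma^\nu=\{(x,\theta)\in\Gamma_-:\theta\cdot\nu>0\}\cup\{(x,\theta)\in\Gamma_+:\theta\cdot\nu<0\}.
\]

\begin{definition}
The operator $\A$ is \emph{causal} if, for all $\nu\in S^{n-1}$ and $s\in\Rm$, every boundary field that vanishes on $\Gamma^\nu\cap\{x\cdot\nu<s\}$ vanishes on $(\Gamma_-\cup\Gamma_+)\cap\{x\cdot\nu<s\}$.
\end{definition}

In words, any spatial coordinate can play the part of time. Our main result is the following.

\begin{theorem}\label{thm3}
Let $n\ge3$. A bounded operator on $L^1(\LL)$ is the albedo operator of an admissible pair if and only if it is dominated and causal.
\end{theorem}

Together with \cite{ST}, this puts the gauge classes in bijection with the dominated causal operators. In particular, causality alone forces the whole multiple scattering part of the kernel to be the one produced by \eqref{transport}.

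In the plane a third condition appears. Let $\A$ be dominated and causal, let $B=A^{-1}\A-I$, and let $P_\nu$ be multiplication by the indicator of $\{\theta_\ell\cdot\nu<0\}$. We shall see that
\begin{equation}\label{Unu}
U_\nu=(I+P_\nu B)^{-1}
\end{equation}
exists for every $\nu$. If $\nu=\nu(m)$ is a measurable function of the line $m$, let $U[\nu]$ be the operator whose column at $m$ is the column of $U_{\nu(m)}$ at $m$; Section \ref{sec:causal} makes this precise. For $z\in\overline\Omega$, let $d_z(m)$ be the distance from $z$ to the line $m$, let $\nu_z(m)$ be the unit vector pointing from $z$ to the nearest point of $m$, and put
\begin{equation}\label{Vz}
V_z=U[\nu_z].
\end{equation}
This is a Fredholm operator of index zero, built from $\A$ alone. When $n=2$, let $\theta^\perp$ be $\theta$ rotated by $\pi/2$, and let $U^\pm=U[\pm\theta_m^\perp]$.

\begin{theorem}\label{thm2}
Let $n=2$. A bounded operator $\A$ on $L^1(\LL)$ is the albedo operator of an admissible pair if and only if it is dominated and causal and $V_z$ is injective for every $z\in\overline\Omega$. The last condition does not follow from the other two.

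When the conditions hold, the solution $G_z$ of the linear equation $V_zG_z=U^+-U^-$ has a kernel $G_z(\ell,m)$ that is continuous in $z$. Put
\begin{gather}
q(x,\theta',\theta)=\big(\theta\cdot(\theta')^\perp\big)\,G_x(\ell_{x,\theta},\ell_{x,\theta'}),\label{formula}\\
a(x,\theta)=-\frac{\log A(\ell_{x,\theta})}{|\ell_{x,\theta}|},\qquad
k(x,\theta',\theta)=\frac{\phi_a(x,\theta)}{\phi_a(x,\theta')}\,q(x,\theta',\theta),\label{ak}
\end{gather}
where $\phi_a(x,\theta)=\exp\big(-\int_{x_-(\ell_{x,\theta})}^x a(\cdot,\theta)\,ds\big)$. The admissible pairs with albedo operator $\A$ are those gauge equivalent to $(a,k)$.
\end{theorem}

The formula implies, as a by-product, that planar uniqueness up to gauge needs no smallness. It uses the whole boundary, and this cannot be avoided for any medium.

\begin{theorem}\label{thmpartial}
Let $\Omega\subset\Rm^2$ be strictly convex, let $(a,k)$ be admissible, and let $J\subset\partial\Omega$ be a nonempty open arc. For small $|t|$ there are admissible pairs $(a,k_t)$, no two of them gauge equivalent, with $\|k_t-k\|_\infty\le C|t|$ and
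\[
\A_tf=\A f\ \text{ outside } J\qquad\text{whenever } f=0 \text{ on } J .
\]
\end{theorem}

Since $k_t$ is uniformly close to $k$, positive lower bounds and strict subcritical inequalities are preserved.

To prove sufficiency we have to construct the field inside $\Omega$ from the boundary operator. Causality attaches to each line $m$ and each normal $\nu$ a boundary field that consists of a beam along $m$ and of radiation confined to the half-space above $m$. The operator $V_z$ superposes those fields whose half-spaces face away from $z$. Only the beams through $z$ can then be felt at $z$, so $u(z,\theta)$ ought to be the value of $V_z^{-1}f$ at $\ell_{z,\theta}$. For $n\ge3$ a half-space can be turned continuously about its line until it faces away from $z$, and we show that this makes $V_z$ invertible. For $n=2$ a line has two normals and no path joins them.

Several of the ideas have precedents. Transport problems with data at either end of each chord are considered in \cite{BJ2}. Volterra operators and linear inversion equations for hyperbolic systems in the plane go back to Nizhnik and Tarasov \cite{NT1}; see also \cite{SF}. Their note \cite{NT2}, whose text we could not consult, concerns inverse scattering for a one-velocity transport equation and may be the closest precedent for \eqref{formula}. Obtaining a differential equation by differentiating a linear integral equation is the dressing method \cite{ZS}. Our rotation of half-spaces is a real-variable counterpart of the $\bar\partial$ compatibility conditions of \cite{NA,HN}. The operators $V_z$ were suggested by the theory of planar networks \cite{CIM,MS}, and Section \ref{sec:darboux} uses a binary Darboux transformation \cite{MaS}. No result from these works is needed in the proofs.

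\section{Preliminary estimates}

Put $W=N+N^2$. This operator is symmetric and bounded on $L^1(\LL)$ and $L^\infty(\LL)$. We write $Wg(\ell)=\int g(m)\,W(\ell,dm)$, where the measure $W(\ell,\cdot)$ is defined for every $\ell$. By symmetry, a null set of $\LL$ is $W(\ell,\cdot)$-null for a.e.\ $\ell$. The symbol $\one_E$ denotes both the indicator of $E$ and multiplication by it. Constants $C$ may depend on $\Omega$ and on the operator or coefficients at hand, but not on the points $z,z'$, the directions $\nu$ or the radii $r$ below.

\begin{lemma}\label{lemW}
{\rm(i)} The kernel of $N^2$ is $w(\ell,m)=2\int_\ell\int_m|x-y|^{1-n}$, and $|\ell||m|\le Cw(\ell,m)$. Moreover $W^2\le CN^2$, and for $j\ge n+2$ the kernel of $W^j$ is at most $C_j|\ell||m|$.

{\rm(ii)} $W\one_{\{\theta_m\in E\}}\le C|E|$ for $E\subset S^{n-1}$.

{\rm(iii)} $W\one_{\{d_z\le r\}}\le Cr^{1/2}$. If $n\ge3$, then $N^2\one_{\{d_z\le r\}}\le Cr^{3/2}$.

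{\rm(iv)} If $n=2$, the kernel of $N$ is $|\theta_\ell\cdot\theta_m^\perp|^{-1}$ for lines crossing in $\Omega$ and zero otherwise. Also $w(\ell,m)\le C|\theta_\ell\cdot\theta_m^\perp|^{-1}$, and $W\one_E\le C|E|^{1/2}$ for $E\subset\LL$.
\end{lemma}

\begin{proof}
In polar coordinates, $X^*X$ has kernel $2|x-y|^{1-n}$ on $\Omega$. Each of its powers has kernel at most $C|x-y|^{1-n}$, and the powers beyond the $n$th have bounded kernels. Since $N^j=X(X^*X)^{j-1}X^*$, (i) follows. Part (ii) holds for $N$ by definition, hence for $N^2$.

For $0\le s\le n-1$,
\[
X^*\one_{\{d_z\le r\}}(y)\le C\min(1,r/|y-z|)^{n-1}\le Cr^s|y-z|^{-s}.
\]
The integrals of $|y-z|^{-1/2}$ over chords are uniformly bounded, so $s=1/2$ gives the first estimate in (iii). For the second, take $s=3/2$ and use $X^*X|\cdot-z|^{-3/2}\le C|\cdot-z|^{-1/2}$.

In the plane, the lines $m=\ell_{y,\theta'}$ with $y\in\ell$ carry the measure
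\begin{equation}\label{crofton}
dm=|\theta_\ell\cdot(\theta')^\perp|\,ds(y)\,d\theta',
\end{equation}
which gives the kernel of $N$. The map $(x,y)\mapsto x-y$ on $\ell\times m$ has Jacobian $|\theta_\ell\cdot\theta_m^\perp|$, which gives the bound on $w$. Splitting at $|\theta_\ell\cdot\theta_m^\perp|=\delta$ yields $N\one_E\le C\delta+|E|/\delta$. Take $\delta=|E|^{1/2}$.
\end{proof}

Let $\D$ be the space of operators $Y$ on $L^1(\LL)$ with $|Yf|\le CW|f|$, normed by the best constant. Define $\D_2\subset\D$ in the same way with $N^2$ in place of $W$. Products of elements of $\D$ lie in $\D_2$, by (i). By (ii), $\D$ contains no multiplication operator but zero, so a dominated operator determines its function $A$. For bounded $p$ let
\[
Q_pf(\ell)=\int_\ell\int_{S^{n-1}}p(y,\omega,\theta_\ell)f(\ell_{y,\omega})\,d\omega\,ds(y).
\]

\begin{lemma}\label{lemD}
Let $Y\in\D$.

{\rm(i)} $Yf(\ell)=\int b(\ell,m)f(m)\,W(\ell,dm)$ with $b$ bounded. In particular $Y=Q_p+R$ with $p$ bounded and $R\in\D_2$, and $|Y^*g|\le CW|g|$.

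{\rm(ii)} $I+Y$ is Fredholm of index zero on $L^1(\LL)$, and its null vectors are bounded.

{\rm(iii)} If $I+Y$ is injective, then $(I+Y)^{-1}-I+Y\in\D_2$. Its norm there is controlled by $\|Y\|_\D$ and by the norm of $(I+Y)^{-1}$ on either $L^1$ or $L^\infty$.
\end{lemma}

\begin{proof}
For a finite partition $\{E_i\}$ of $\LL$, assign to the step function $\sum c_{ij}\one_{E_i\times E_j}$ the number $\sum c_{ij}\int_{E_i}Y\one_{E_j}$. This functional is bounded on $L^1(W(\ell,dm)\,d\ell)$, so it is represented by a bounded function $b$. Take $p(y,\omega,\theta)=b(\ell_{y,\theta},\ell_{y,\omega})$.

Let $j=n+2$. The operator $Y^j$ has a bounded kernel. It therefore maps $L^1$ to $L^\infty$ and is Hilbert--Schmidt on $L^2$, so $Y^{2j}$ is compact on $L^1$. This proves (ii). For (iii) write
\[
(I+Y)^{-1}=\sum_{i<2j}(-Y)^i+Y^j(I+Y)^{-1}Y^j .
\]
The last term applied to $f$ is at most $C|\ell|\int|m||f(m)|\,dm\le CN^2|f|(\ell)$.
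\end{proof}

\section{The forward problem}\label{sec:forward}

The substitution $u=\phi_a\tilde u$, with $\phi_a$ as in Theorem \ref{thm2}, turns \eqref{transport} into
\begin{equation}\label{reduced}
\theta\cdot\nabla u=Ku,\qquad Ku(x,\theta)=\int_{S^{n-1}}q(x,\theta',\theta)u(x,\theta')\,d\theta',
\end{equation}
where $q=k\,\phi_a(x,\theta')/\phi_a(x,\theta)$ and we have dropped the tilde. The albedo operator of $(a,k)$ is that of $(0,q)$ multiplied by $A(\ell)=\exp(-\int_\ell a)$. Gauge equivalent pairs have the same $A$ and $q$. Conversely, two pairs with the same $A$ and $q$ are equivalent through $\phi=\phi_{\tilde a}/\phi_a$. Every $A$ with $|\log A|\le C|\ell|$ and every bounded $q$ occur, by \eqref{ak}. Finally, division by $A$ affects neither domination nor causality. \emph{We may therefore assume from now on that $a=0$, $A=1$ and $\A=I+B$.}

We extend $q$ by zero outside $\Omega$, so that solutions extend to entire lines. The restriction of a solution to $\Gamma^\nu$, viewed as a function on $\LL$, is called its \emph{lower data}.

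\begin{lemma}\label{lemside}
Let $q$ be bounded and $\nu\in S^{n-1}$. For every $h\in L^1(\LL)$, equation \eqref{reduced} has exactly one solution with lower data $h$. For a.e.\ $\ell$ and all $x\in\ell$,
\begin{equation}\label{sidebound}
|u(x,\theta_\ell)-h(\ell)|\le CW|h|(\ell).
\end{equation}
If $h$ is supported on chords contained in $\{x\cdot\nu\ge s\}$, then $u(x,\theta)=h(\ell_{x,\theta})$ wherever $x\cdot\nu<s$. In particular, $u=0$ on $\overline\Omega\cap\{x\cdot\nu<s\}$.
\end{lemma}

\begin{proof}
Let $L F(x,\theta)$ be the integral of $F(\cdot,\theta)$ over the part of the chord of $\ell_{x,\theta}$ that lies below $x$, multiplied by $\operatorname{sgn}(\theta\cdot\nu)$. The problem is equivalent to $u=h+LF$, where $F=Kh+KLF$. With $|F|_*(x)=\operatorname{ess\,sup}_\theta|F(x,\theta)|$ we have $|Kh|_*\le CX^*|h|$ and $|KLF|_*\le C\mathcal V|F|_*$, where
\[
\mathcal V\psi(x)=\int_{\Omega\cap\{y\cdot\nu<x\cdot\nu\}}|x-y|^{1-n}\psi(y)\,dy .
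\]
In the norm $\|e^{-\lambda x\cdot\nu}\psi\|_{L^1(\Omega)}$, the norm of $\mathcal V$ is at most
\[
\int_{|v|<\operatorname{diam}\Omega,\ v\cdot\nu>0}|v|^{1-n}e^{-\lambda v\cdot\nu}\,dv ,
\]
which tends to zero as $\lambda\to\infty$. So there is a unique $F$, given by a Neumann series. It vanishes below height $s$ if $Kh$ does.

Each $\mathcal V^i$, $i\ge1$, is at most $C_iX^*X$, and $\mathcal V^{n+1}$ has a bounded kernel. The series thus gives $|F|_*\le C(X^*+X^*XX^*)|h|$, and \eqref{sidebound} follows.
\end{proof}

Let $T_\pm h=u|_{\Gamma_\pm}$. By \eqref{sidebound}, $T_\pm\in I+\D$. The series also shows that these operators depend continuously on $q\in L^\infty$. With Lemma \ref{lemD} we obtain the necessity of our two conditions.

\begin{corollary}\label{cornec}
The pair $(0,q)$ is admissible if and only if $T_-$ is invertible. Its albedo operator $T_+T_-^{-1}$ is then dominated and causal, and the solution with incoming data $f$ satisfies
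\begin{equation}\label{inbound}
|u(x,\theta_\ell)-f(\ell)|\le CW|f|(\ell)\quad\text{for a.e.\ $\ell$ and all $x\in\ell$}.
\end{equation}
\end{corollary}

\section{Causal operators and the interior field}\label{sec:causal}

In this section $B\in\D$ and $I+B$ is causal. No medium is given.

The lower data of the boundary field of $f$ are $(I+P_\nu B)f$. Causality with large $s$ says that $I+P_\nu B$ is injective, so the inverse \eqref{Unu} exists. Thus $U_\nu h$ is the incoming part of the boundary field with lower data $h$. By Lemma \ref{lemW}(ii),
\[
\|(P_\nu-P_{\nu'})B\|_{L^1\to L^1}\le C|\nu-\nu'|.
\]
Since the sphere is compact, $U_\nu$ is uniformly bounded on $L^1$ and Lipschitz in $\nu$. By Lemma \ref{lemD}, $U_\nu-I$ and $B_\nu:=BU_\nu$ are uniformly bounded in $\D$. The resolvent identity reads
\begin{equation}\label{resolvent}
U_{\nu'}-U_\nu=U_\nu(P_\nu-P_{\nu'})B_{\nu'} .
\end{equation}
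The function $B_\nu h$ is the difference of the boundary field at the two ends of a chord. Hence causality gives
\begin{equation}\label{causalB}
\one_{\{\max_\ell x\cdot\nu<s\}}\;B_\nu\;\one_{\{\min_m x\cdot\nu\ge s\}}=0,
\end{equation}
where the maximum and the minimum are taken over the chords.

If a function $\nu:\LL\to S^{n-1}$ takes the values $\nu_i$ on the sets $E_i$ of a finite partition, define $U[\nu]=\sum U_{\nu_i}\one_{E_i}$. Then
\[
\|U[\nu]-U[\nu']\|_{L^1\to L^1}\le C\|\nu-\nu'\|_\infty,\qquad |U[\nu]f-f|\le CW|f| .
\]
The definition and both bounds extend by uniform approximation to all measurable $\nu$. This defines $V_z$ in \eqref{Vz}, and $V_z-I$ is bounded in $\D$ uniformly in $z$.

\begin{lemma}\label{lemaway}
Let $r>0$, and let $c\in L^1(\LL)$ vanish on $\{d_z\le r\}$. Then $V_zc$ is an $L^1$ limit of finite sums of functions $U_\nu h$. In each of them $h$ vanishes on $\{d_z\le r\}$, and is supported on chords contained in a half-space $\{x\cdot\nu\ge s\}$ that is disjoint from the ball $\{|x-z|\le r\}$.
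\end{lemma}

\begin{proof}
By density, suppose that $c$ is supported in $\{d_z>r+2\eps\}$ for some $\eps>0$. On a line $m$ we have $(x-z)\cdot\nu_z(m)=d_z(m)$. If a simple function $\nu$ is close enough to $\nu_z$, then $(x-z)\cdot\nu(m)\ge r+\eps$ on all chords in the support of $c$. The sums $U[\nu]c=\sum U_{\nu_i}(\one_{E_i}c)$ have the required form.
\end{proof}

In Sections \ref{sec:3d} and \ref{sec:2d} we shall verify the following two properties, for $z,z'\in\overline\Omega$ and $r>0$:
\begin{gather}
V_z \text{ is invertible and } \|V_z^{-1}-I\|_\D\le C,\label{H1}\\
\one_{\{d_z\le r\}}\,V_z^{-1}V_{z'}\,\one_{\{d_{z'}>r+|z-z'|\}}=0 .\label{H2}
\end{gather}
Fix a countable dense set $Z\subset\Omega$.

\begin{proposition}\label{propfield}
Assume \eqref{H1} and \eqref{H2}. Let $f\in L^\infty(\LL)$ and $c_z=V_z^{-1}f$. There is a bounded measurable function $u$ such that, for a.e.\ $\ell$,
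\begin{equation}\label{holder}
|u(x,\theta_\ell)-c_z(\ell)|\le C\|f\|_\infty|x-z|^{1/2}\quad\text{for all } x\in\ell\cap\overline\Omega,\ z\in Z .
\end{equation}
Moreover $u|_{\Gamma_-}=f$ and $u|_{\Gamma_+}=(I+B)f$.

If these functions $u$ solve \eqref{reduced} with one bounded $q$ for all $f$, then $(0,q)$ is admissible and its albedo operator is $I+B$.
\end{proposition}

\begin{proof}
Let $\|f\|_\infty\le1$, so that $\|c_z\|_\infty\le C$. We have $c_z=V_z^{-1}V_{z'}c_{z'}$ and $d_{z'}\le d_z+|z-z'|$. So \eqref{H2} gives
\begin{equation}\label{difference}
c_z-c_{z'}=(V_z^{-1}V_{z'}-I)\big(\one_{\{d_{z'}\le r+|z-z'|\}}c_{z'}\big)\quad\text{a.e.\ on }\{d_z\le r\}.
\end{equation}
Use this for rational $r$, together with Lemma \ref{lemW}(iii). For a.e.\ $\ell$ and all $z,z'\in Z$ we get
\[
|c_z(\ell)-c_{z'}(\ell)|\le C\big(d_z(\ell)+|z-z'|\big)^{1/2}.
\]
For $x$ on the chord, $d_z(\ell)\le|x-z|$. Therefore $u(x,\theta_\ell):=\lim_{Z\ni z\to x}c_z(\ell)$ exists and satisfies \eqref{holder}. It is measurable, because we may choose $z$ as a Borel function of $x$ when taking the limit.

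By Lemma \ref{lemaway} and causality, the boundary field of $V_z(\one_{\{d_z>r\}}c_z)$ vanishes at the boundary points within distance $r$ of $z$. On the lines with $|x_-(\ell)-z|\le r$ we thus have
\[
f=V_z(\one_{\{d_z\le r\}}c_z)=c_z+O(r^{1/2}).
\]
Letting $z\to x_-(\ell)$ and $r\to0$ gives $u|_{\Gamma_-}=f$. The same argument with $(I+B)V_z\in I+\D$ in place of $V_z$ gives $u|_{\Gamma_+}=(I+B)f$.

Suppose finally that $u$ solves \eqref{reduced}. Its lower data are $(I+P_\nu B)f$. Hence
\[
T_-(I+P_\nu B)=I,\qquad T_+(I+P_\nu B)=I+B,
\]
first on bounded functions and then on $L^1$. So $T_-=U_\nu$ is invertible and $T_+T_-^{-1}=I+B$. Corollary \ref{cornec} completes the proof.
\end{proof}

\section{Characterization in three or higher dimensions}\label{sec:3d}

In this section we prove Theorem \ref{thm3}. Necessity is Corollary \ref{cornec}, so let $n\ge3$, let $B\in\D$, and let $I+B$ be causal.

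For $g\in L^\infty(\LL)$ put $g_\nu=U_\nu^*g$. The map $\nu\mapsto g_\nu$ is Lipschitz into $L^\infty$. Starting from a countable dense set of directions, we can choose a Borel version of $g_\nu(m)$ that is bounded, and Lipschitz in $\nu$ for every $m$. Then
\begin{equation}\label{adjointV}
V_z^*g(m)=g_{\nu_z(m)}(m)\quad\text{a.e.}
\end{equation}

The first lemma describes how $g_\nu$ changes when $\nu$ turns. Let $\nu(t)$ be a great circle with unit speed. For a line $m'$, let $t(m')$ be the zero of $t\mapsto\theta_{m'}\cdot\nu(t)$ in $[0,\pi)$. It is unique for almost all directions $\theta_{m'}$ and is uniformly distributed. By Lemma \ref{lemW}(ii), for every $m$,
\begin{equation}\label{equi}
W\big(m,\{t(m')\in E\}\big)\le C|E|,\qquad E\subset[0,\pi).
\end{equation}

\begin{lemma}\label{lemrot}
For all $m$ outside a null set, all great circles and all $\alpha\in[0,\pi]$,
\[
|g_{\nu(\alpha)}(m)-g_{\nu(0)}(m)|\le C\int_\Lambda|g_{\nu(t(m'))}(m')|\,W(m,dm').
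\]
Here $\Lambda$ is the set of $m'$ such that $t=t(m')$ satisfies $t\le\alpha$ and $\max_{m'}x\cdot\nu(t)\ge\min_mx\cdot\nu(t)$. The constant does not depend on $g$.
\end{lemma}

\begin{proof}
By \eqref{resolvent}, $g_{\nu'}-g_\nu=B_{\nu'}^*\big((P_\nu-P_{\nu'})g_\nu\big)$. Apply the adjoint of \eqref{causalB}, with rational $s$ increasing to $\min_mx\cdot\nu'$. We obtain
\[
|g_{\nu'}(m)-g_\nu(m)|\le C\int|g_\nu|\,|P_\nu-P_{\nu'}|\,\one_{\{\max_{m'}x\cdot\nu'\ge\min_mx\cdot\nu'\}}\,W(m,dm')
\]
for $\nu,\nu'$ in a countable dense set and $m$ outside one null set. The last indicator is upper semicontinuous in $\nu'$, and the lines orthogonal to a given vector are $W(m,\cdot)$-null. By the reverse Fatou lemma, the inequality extends to all $\nu,\nu'$.

Apply it to consecutive points $\nu(t_i),\nu(t_{i+1})$ of a partition of $[0,\alpha]$. Up to a $W(m,\cdot)$-null set, $|P_{\nu(t_i)}-P_{\nu(t_{i+1})}|$ is the indicator of $\{t_i<t(m')<t_{i+1}\}$. Sum over $i$, let the mesh tend to zero, and use the reverse Fatou lemma again.
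\end{proof}

For $\nu\perp\theta_m$, the function $(x-z)\cdot\nu$ is constant on $m$. Denote its value by $H_z(m,\nu)$. The next estimate is the main step of the proof.

\begin{lemma}\label{lemkey}
Let $z\in\overline\Omega$, $r\in\Rm$, and $\eta=\|V_z^*g\|_{L^\infty(\{d_z>r\})}$. Then, for a.e.\ $m$,
\[
|g_\nu(m)|\le C\eta\quad\text{for all }\nu\perp\theta_m\text{ with }H_z(m,\nu)>r .
\]
The constant does not depend on $g$, $z$ or $r$.
\end{lemma}

\begin{proof}
For $\lambda\ge1$ let
\[
M(m)=\sup\{e^{\lambda H_z(m,\nu)}|g_\nu(m)|:\ \nu\perp\theta_m,\ H_z(m,\nu)>r\},
\]
with $M(m)=0$ if the set is empty. This function is bounded, and it is measurable by continuity in $\nu$.

Fix $m$ with $d=d_z(m)>0$, and $\nu$ as in the supremum. Then $d>r$. Because $n\ge3$, there is a great circle $\nu(t)$ \emph{orthogonal to $\theta_m$} with $\nu(0)=\nu_z(m)$ and $\nu(\alpha)=\nu$ for some $\alpha\in[0,\pi]$. Along it, $H_z(m,\nu(t))=d\cos t$. If $m'\in\Lambda$ and $t=t(m')$, then $\nu(t)\perp\theta_{m'}$ and
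\[
H_z(m',\nu(t))\ge d\cos t\ge d\cos\alpha>r .
\]
Hence $|g_{\nu(t)}(m')|\le e^{-\lambda d\cos t}M(m')$. Put $\eta_\lambda=e^{\lambda\operatorname{diam}\Omega}\eta$. By Lemma \ref{lemrot} and \eqref{adjointV}, for a.e.\ $m$ and all such $\nu$,
\begin{equation}\label{volterra}
e^{\lambda d\cos\alpha}|g_\nu(m)|\le\eta_\lambda+C\int_{t(m')\le\alpha}e^{-\lambda d(\cos t(m')-\cos\alpha)}M(m')\,W(m,dm').
\end{equation}

We use \eqref{volterra} in two ways. First, it gives
\[
M\le\eta_\lambda+CWM .
\]
Second, $\cos t-\cos\alpha\ge2\pi^{-2}(\alpha-t)^2$ for $0\le t\le\alpha\le\pi$. Together with \eqref{equi}, this gives
\[
M\le\eta_\lambda+C\|M\|_\infty\min\big(1,(\lambda d_z)^{-1/2}\big).
\]
Insert the second inequality into the first. Splitting at $d_z=\lambda^{-1/2}$ and using Lemma \ref{lemW}(iii), we get
\[
\|M\|_\infty\le C\eta_\lambda+C\lambda^{-1/4}\|M\|_\infty ,
\]
with $C$ independent of $\lambda$. Fix $\lambda$ so large that the last term can be absorbed. Since $|H_z|\le\operatorname{diam}\Omega$, the lemma follows.
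\end{proof}

\begin{proposition}
Properties \eqref{H1} and \eqref{H2} hold.
\end{proposition}

\begin{proof}
Take $r<-\operatorname{diam}\Omega$ in Lemma \ref{lemkey}. Then $|g_\nu(m)|\le C\|V_z^*g\|_\infty$ for a.e.\ $m$ and all $\nu\perp\theta_m$. Fix a direction $\nu_0$. For each $m$, join $\nu_0$ by an arc of a great circle to a vector orthogonal to $\theta_m$. Lemma \ref{lemrot} gives $\|g_{\nu_0}\|_\infty\le C\|V_z^*g\|_\infty$. As $g=(I+P_{\nu_0}B)^*g_{\nu_0}$, we conclude that
\[
\|g\|_\infty\le C\|V_z^*g\|_\infty .
\]
So the Fredholm operator $V_z$ is onto, hence invertible, and $\|V_z^{-1}\|_{L^1\to L^1}\le C$. Lemma \ref{lemD}(iii) yields \eqref{H1}.

Now let $\psi\in L^\infty$ be supported in $\{d_z\le r\}$, and let $g=(V_z^*)^{-1}\psi$. Lemma \ref{lemkey} applies with $\eta=0$. Since
\[
H_z(m,\nu_{z'}(m))\ge d_{z'}(m)-|z-z'|,
\]
it shows, with \eqref{adjointV}, that $V_{z'}^*g=0$ on $\{d_{z'}>r+|z-z'|\}$. This is the adjoint of \eqref{H2}.
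\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Write $B=Q_p+R$ with $R\in\D_2$. By Proposition \ref{propfield}, it is enough to show that the function $u$ constructed there solves \eqref{reduced} with $q=p$. Let $\|f\|_\infty\le1$.

By Lemma \ref{lemD}(iii), $U_\nu-I+P_\nu Q_p$ is uniformly bounded in $\D_2$. Approximating $\nu_z$ by simple functions, we see that so is $V_z-I+Q_{p\epsilon_z}$, where
\[
\epsilon_z(y,\omega,\theta)=\one_{\{\theta\cdot\Pi_\omega(y-z)<0\}}
\]
and $\Pi_\omega$ is the orthogonal projection onto $\omega^\perp$. Here we used that $\nu_z(\ell_{y,\omega})$ is a positive multiple of $\Pi_\omega(y-z)$. With \eqref{H1}, it follows that
\begin{equation}\label{expansion}
V_z^{-1}V_{z'}-I=Q_{p(\epsilon_z-\epsilon_{z'})}+R_{z,z'},\qquad\|R_{z,z'}\|_{\D_2}\le C .
\end{equation}

Take a line $\ell$, with direction $\theta$, outside the countably many null sets on which our a.e.\ statements fail for $z,z'\in Z$ and rational $r$. We may also assume that \eqref{holder} holds on $\ell_{y,\omega}$ for a.e.\ $(y,\omega)$ with $y$ on the chord of $\ell$. Let $x'$ and $x=x'+\delta\theta$, $\delta>0$, be points of that chord, and fix a rational $r\in(\delta,2\delta)$. Let $z,z'\in Z$ be close to $x,x'$ respectively. The set $E=\{d_{z'}\le r+|z-z'|\}$ is then contained in $\{d_{z'}\le4\delta\}$. By \eqref{difference}, \eqref{expansion} and the second estimate in Lemma \ref{lemW}(iii),
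\[
\Big|c_z(\ell)-c_{z'}(\ell)-\int_\ell\int p\,(\epsilon_z-\epsilon_{z'})\,(\one_Ec_{z'})(\ell_{y,\omega})\,d\omega\,ds(y)\Big|\le C\delta^{3/2}.
\]

If $y=x+t\theta$, then $\theta\cdot\Pi_\omega(y-x)=t|\Pi_\omega\theta|^2$. Consequently, as $z\to x$ and $z'\to x'$, the difference $\epsilon_z-\epsilon_{z'}$ converges a.e.\ to the indicator of the segment $x'<y<x$. For $y$ on that segment, $\ell_{y,\omega}\in E$ eventually, and $c_{z'}(\ell_{y,\omega})=u(y,\omega)+O(\delta^{1/2})$ by \eqref{holder}. In the limit,
\[
\Big|u(x,\theta)-u(x',\theta)-\int_{x'}^x\int p(y,\omega,\theta)u(y,\omega)\,d\omega\,ds(y)\Big|\le C\delta^{3/2}.
\]
Divide any segment of the chord into $j$ equal parts, add these inequalities, and let $j\to\infty$. The total error tends to zero, and we obtain \eqref{reduced} in integrated form.
\end{proof}

\section{Characterization in two dimensions}\label{sec:2d}

In this section we prove Theorem \ref{thm2}, except for the independence of the third condition, which is shown in Section \ref{sec:darboux}. We begin with necessity.

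\begin{proposition}\label{propnec2}
Let $n=2$, and let $I+B$ be the albedo operator of an admissible pair $(0,q^0)$. Then every $V_z$ is injective. If $u^0$ is the solution with incoming data $f\in L^\infty$, and $y_z(\ell)$ is the point of the line $\ell$ nearest to $z$, then
\begin{equation}\label{true}
|V_z^{-1}f(\ell)-u^0(y_z(\ell),\theta_\ell)|\le C\|V_z^{-1}f\|_\infty\,d_z(\ell)^{1/2}\quad\text{a.e.}
\end{equation}
\end{proposition}

\begin{proof}
Put $\mathcal Ef(\ell)=u^0(y_z(\ell),\theta_\ell)$. By \eqref{inbound}, $Y=\mathcal EV_z-I$ belongs to $\D$, with norm bounded uniformly in $z$. Let $U_\nu h$ be as in Lemma \ref{lemaway}. If $d_z(\ell)\le r$, then $y_z(\ell)$ lies below the half-space that carries $h$. Lemma \ref{lemside} then gives $\mathcal EU_\nu h(\ell)=h(\ell)=0$. Hence
\begin{equation}\label{triang}
\one_{\{d_z\le r\}}\,Y\,\one_{\{d_z>r\}}=0,\qquad r>0 .
\end{equation}

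Suppose that $V_zc=0$. Then $c$ is bounded and $c=-Yc$. Assume that $c=0$ a.e.\ on $\{d_z\le r\}$, as is the case for $r=0$. The set $\{r<d_z\le r+\eps\}$ has measure at most $C\eps$. By \eqref{triang} and Lemma \ref{lemW}(iv),
\[
\|c\|_{L^\infty(\{d_z\le r+\eps\})}\le C\eps^{1/2}\|c\|_{L^\infty(\{d_z\le r+\eps\})}.
\]
So $c$ vanishes on $\{d_z\le r+\eps\}$ for a fixed small $\eps$. After finitely many steps, $c=0$.

For $c=V_z^{-1}f$ we have $\mathcal Ef-c=Yc$. Now \eqref{triang} and Lemma \ref{lemW}(iii) give \eqref{true}.
\end{proof}

Next we prove sufficiency. Let $B\in\D$, let $I+B$ be causal, and let all $V_z$ be injective. Let $\chi_z$ be the indicator of the set of lines with $\nu_z(m)=\theta_m^\perp$. Then $V_z=U^+\chi_z+U^-(1-\chi_z)$, and
\begin{equation}\label{jump}
V_{z'}-V_z=(U^+-U^-)(\chi_{z'}-\chi_z).
\end{equation}
The function $\chi_{z'}-\chi_z$ is supported on lines that separate $z$ from $z'$. On such lines both $d_z$ and $d_{z'}$ are at most $|z-z'|$.

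It follows that $V_z^{-1}V_{z'}c=c$ when $c$ is supported in $\{d_{z'}>r+|z-z'|\}$. On that set $d_z>r$, so \eqref{H2} holds. By \eqref{jump} and Lemma \ref{lemW}(iii), $V_z$ is continuous in $z$ in the operator norm of $L^\infty$. Each $V_z$ is invertible on $L^\infty$, by Lemma \ref{lemD}, and $\overline\Omega$ is compact. The inverses are therefore uniformly bounded on $L^\infty$, and Lemma \ref{lemD}(iii) gives \eqref{H1}.

The operators $G_z=V_z^{-1}(U^+-U^-)$ are thus uniformly bounded in $\D$. In the plane $W$ has a kernel $W(\ell,m)$, and so $|G_z(\ell,m)|\le CW(\ell,m)$. From \eqref{jump},
\begin{equation}\label{Gdiff}
c_z-c_{z'}=G_z(\chi_{z'}-\chi_z)c_{z'},\qquad G_z-G_{z'}=G_z(\chi_{z'}-\chi_z)G_{z'} .
\end{equation}
Hence, for a.e.\ $(\ell,m)$ and all $z,z'\in Z$,
\[
|G_z(\ell,m)-G_{z'}(\ell,m)|\le C\int_{\{d_z\le|z-z'|\}}W(\ell,m')W(m',m)\,dm' .
\]
For a.e.\ $(\ell,m)$ the integrand is integrable over $\LL$, by Lemma \ref{lemW}(i) and (iv). The domain of integration has measure at most $C|z-z'|$. So $z\mapsto G_z(\ell,m)$ is uniformly continuous on $Z$. By the same estimate, its continuous extension is the kernel of $G_z$ for every $z\in\overline\Omega$.

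By \eqref{crofton}, null sets of pairs of lines pull back to null sets of triples $(x,\theta',\theta)$. Formula \eqref{formula} therefore defines a measurable function $q$. It is bounded, by Lemma \ref{lemW}(iv).

We now show that the function $u$ of Proposition \ref{propfield} solves \eqref{reduced} with this $q$. Let $\|f\|_\infty\le1$. Take $\ell$ outside a null set, and $x'$, $x=x'+\delta\theta$ on its chord, as in the proof of Theorem \ref{thm3}. As $z\to x$ and $z'\to x'$, the function $(\chi_{z'}-\chi_z)(m)$ tends to $\operatorname{sgn}(\theta\cdot\theta_m^\perp)$ if $m$ crosses the segment from $x'$ to $x$, and to zero for almost all other $m$. Pass to the limit in the first identity of \eqref{Gdiff}, using \eqref{crofton} and \eqref{holder}. We get
\[
u(x,\theta)-u(x',\theta)=\int_{x'}^x\int_{S^1}\big(\theta\cdot(\theta')^\perp\big)G_x(\ell,\ell_{y,\theta'})\,u(y,\theta')\,d\theta'\,ds(y)+O(\delta^{3/2}).
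\]
Add these identities over a partition of any segment, and refine the partition. The integrands are bounded and $G_x$ is continuous in $x$. In the limit $G_x$ is therefore replaced by $G_y$, which gives \eqref{reduced}. By Proposition \ref{propfield}, $(0,q)$ is admissible and has albedo operator $I+B$.

It remains to show that any admissible pair $(0,q^0)$ with the same albedo operator has $q^0=q$. By \eqref{true} and \eqref{holder}, $u^0=u$ for every bounded $f$. Hence $\int(q^0-q)(x,\theta',\theta)u(x,\theta')\,d\theta'=0$. Let $O\subset\Omega$ be a disc and $p=\one_O(q^0-q)$. Integrating along chords and using \eqref{inbound}, we find
\[
|Q_pf|\le CX\one_OX^*W|f|\le CX\one_OX^*XX^*|f| .
\]
In terms of kernels, for a.e.\ pair $\ell,m$ that cross at a point $y\in O$,
\[
|q^0-q|(y,\theta_m,\theta_\ell)\le C\int_{\ell\cap O}\int_m|x-x'|^{-1}\,ds(x')\,ds(x).
\]
The constant does not depend on $O$, and the integrand is integrable on the product of the two chords. Let $O$ shrink to $y$ through discs with rational center and radius. This gives $q^0=q$ a.e. In view of the reduction in Section \ref{sec:forward}, the last statement of Theorem \ref{thm2} follows.

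\section{Two constructions in the plane}\label{sec:darboux}

Both constructions come from a binary Darboux transformation of \eqref{reduced}.

\begin{proof}[Proof of Theorem \ref{thmpartial}]
We work with \eqref{reduced}. Shrinking $J$ only strengthens the claim, so we may suppose that its complement contains an open arc. Choose a half-plane $H=\{x\cdot\nu\ge s\}$ that meets $\Omega$, with $H\cap\partial\Omega\subset J$. The adjoint equation
\[
-\theta\cdot\nabla\varphi(x,\theta)=\int q(x,\theta,\theta')\varphi(x,\theta')\,d\theta'
\]
is again of the form \eqref{reduced}. By Lemma \ref{lemside}, it has a bounded solution $\varphi\not\equiv0$ that vanishes on $\Omega\setminus H$.

Consider the lines that enter $\Omega$ outside $J$ and meet $\{x:\varphi(x,\cdot)\not\equiv0\}$ in a set of positive length. They form a set of positive measure. Let $E$ be a subset of small positive measure, and let $\psi$ be the solution of \eqref{reduced} with incoming data $\one_E$. By \eqref{inbound} and Lemma \ref{lemW}(iv), $\psi\ge1/2$ along the lines of $E$. Therefore $\psi(x,\theta)\varphi(x,\theta')\not\equiv0$.

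If $u$ is a bounded solution of \eqref{reduced}, the vector field $\int\theta\,u\varphi\,d\theta$ is divergence free. So there is a Lipschitz function $\Phi_u$ with
\[
\nabla\Phi_u=\int\theta^\perp u\varphi\,d\theta,\qquad\Phi_u=0\ \text{ on }\Omega\setminus H .
\]
For small $|t|$ put
\[
\gamma=1+t\Phi_\psi,\qquad\rho=t\Phi_u/\gamma,\qquad\tilde u=u-\rho\psi .
\]
Then $\nabla\rho=(t/\gamma)\int\theta^\perp\tilde u\varphi\,d\theta$ and $\theta\cdot\nabla\tilde u=K\tilde u-\psi\,\theta\cdot\nabla\rho$. Thus $\tilde u$ solves \eqref{reduced} with the kernel
\[
q_t(x,\theta',\theta)=q(x,\theta',\theta)-\frac{t}{\gamma(x)}\big(\theta\cdot(\theta')^\perp\big)\psi(x,\theta)\varphi(x,\theta').
\]
These kernels are pairwise distinct, so they define distinct gauge classes. They are admissible for small $|t|$, because $T_-$ depends continuously on $q$.

On $\partial\Omega\setminus J$ we have $\rho=0$, and on $J$ the incoming data of $\psi$ vanish. Hence $\tilde u$ has the same incoming data as $u$, and the same outgoing data outside $J$. This proves the theorem for bounded $f$, and the general case follows by density.
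\end{proof}

To show that the third condition in Theorem \ref{thm2} is needed, we apply the same transformation to the vacuum, with a denominator $\gamma$ that vanishes at an interior point.

\begin{proposition}
On the unit disc there is a dominated causal operator for which $V_0$ is not injective.
\end{proposition}

\begin{proof}
Let $b(\ell)$ be the value of $\theta_\ell^\perp\cdot x$ on $\ell$. Fix a direction $\nu_0$, and put
\[
\varphi=\one_{\{\theta_\ell\cdot\nu_0>0,\ |b|<1/2\}},\qquad\psi=b\varphi,\qquad
\Phi_v(x)=\int_{\{b(m)<\theta_m^\perp\cdot x\}}v\varphi\,dm
\]
for $v\in L^1(\LL)$. The function
\[
\gamma(x):=\frac\pi8+\Phi_\psi(x)=\frac12\int_{\theta\cdot\nu_0>0}\min\big((\theta^\perp\cdot x)^2,\tfrac14\big)\,d\theta
\]
vanishes at the origin and nowhere else. For $x\in\partial\Omega$ define
\[
\rho=\Phi_v/\gamma,\qquad\tilde u(x,\theta)=v(\ell_{x,\theta})-\psi(\ell_{x,\theta})\rho(x),\qquad S_\pm v=\tilde u|_{\Gamma_\pm}.
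\]
The operators $S_\pm-I$ have bounded kernels, supported on pairs of chords of length at least $\sqrt3$. By Lemma \ref{lemW}(i) they belong to $\D$.

Suppose that $\tilde u=0$ on $\Gamma^\nu\cap\{x\cdot\nu<s\}$. On the unit circle $\rho$ is absolutely continuous, with derivative $\gamma^{-1}\int(\theta^\perp\cdot\dot x)\varphi\tilde u\,d\theta$. If $x\cdot\nu<s$ and $x'$ is the lower end of the chord $\ell_{x,\theta}$, then
\[
\tilde u(x,\theta)=\psi(\ell_{x,\theta})\big(\rho(x')-\rho(x)\big).
\]
Let $o(t)$ be the oscillation of $\rho$ on the arc of length $2t$ centered at $-\nu$. We get $o(t)\le C\int_0^to$ as long as this arc lies below height $s$. By Gronwall's inequality, $\rho$ equals a constant $\rho_0$ on $\partial\Omega\cap\{x\cdot\nu<s\}$. So $\tilde u=0$ there, and $v=\rho_0\psi$ on every line that meets $\Omega\cap\{x\cdot\nu<s\}$. The function $\Phi_v-\rho_0\gamma$ is then constant in that region and zero on its boundary arc. Thus
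\begin{equation}\label{cap}
\Phi_v=\rho_0\gamma\quad\text{on }\Omega\cap\{x\cdot\nu<s\}.
\end{equation}

If $S_-v=0$, then $\tilde u=0$ on $\Gamma^{\nu_0}$, because $\psi=0$ where $\theta\cdot\nu_0<0$. It follows that $v=\rho_0\psi$ and $\rho_0\Phi_\psi=\rho_0\gamma$, so $\rho_0=0$ and $v=0$. By Lemma \ref{lemD}, $S_-$ is invertible and $\A=S_+S_-^{-1}$ is dominated. Its boundary fields are the functions $\tilde u$, so it is causal.

Consider the nonzero bounded functional $f\mapsto\Phi_v(0)$, where $v=S_-^{-1}f$. By \eqref{cap} and $\gamma(0)=0$, it annihilates every $f$ whose boundary field vanishes in an open half-plane containing the origin. By Lemma \ref{lemaway}, it annihilates the range of $V_0$. So $V_0$ is not onto and, having index zero, is not injective.
\end{proof}

This completes the proof of Theorem \ref{thm2}.

\section{Concluding Remarks}

The two theorems describe the range in terms of the boundary operator alone. In both, the interior field, the transport equation and the well-posedness of the forward problem are conclusions. The dimension enters in two places. For $n\ge3$ the unit normals to a line form a connected set, which makes $V_z$ invertible. For $n\ge3$ also, multiple scattering contributes only $O(\delta^{3/2})$ to the change of $u$ over a segment of length $\delta$, so $q$ is the coefficient of the single scattering term. In the plane the contribution can be of order $\delta$, and \eqref{formula} accounts for it.

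We imposed no sign on the coefficients. The sign of $k$ is that of $q$, so in the plane it is read from \eqref{formula}. For $n\ge3$ the ballistic, single scattering and multiple scattering parts of the kernel are mutually singular measures. A dominated causal operator that preserves positivity therefore comes from a medium with $k\ge0$.

The proofs use the boundedness of $k$, through the class $\D$. They do not cover the kernels that are only integrable in the outgoing direction, which are allowed in \cite{CS,ST}. They also use hyperplanes, and we do not know the corresponding characterization for refractive media.

\end{document}
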